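\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\cof}{cof}

\begin{document}

\title{\bf Shear flows of an ideal fluid: the sharp H\"older threshold for rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hamel and Nadirashvili proved that a $C^2$ steady Euler flow in a strip, tangent to the walls and with speed bounded away from zero, is a shear flow. We show that this holds for weak solutions of class $C^{0,\alpha}$ if and only if $\alpha>7-4\sqrt3\approx0.0718$. The threshold is the same for bounded flows in the half-plane and in the plane. Above it, we prove Bernoulli's law and the $C^{1,\alpha}$ regularity of the pressure and of the direction of the flow. At the critical exponent, we construct non-shear flows arbitrarily close to a uniform stream.
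\end{abstract}

{\small MSC 2020: 35Q31; 76B03; 35B53; 35D30}

\section{Introduction and main results}

Let $\Omega\subset\R^2$ be open. By a \emph{flow} in $\Omega$ we mean a continuous vector field $v=(v^1,v^2)$ which solves the steady Euler equations
\begin{equation}\label{euler}
\dv(v\otimes v)+\nabla p=0,\qquad \dv v=0
\end{equation}
in the sense of distributions, for some distribution $p$. If $v\in C^{0,\alpha}_{loc}(\Omega)$ with $0<\alpha<1$, then $p\in C^{0,\alpha}_{loc}(\Omega)$, by the Schauder estimates for $-\Delta p=\sum\pa_i\pa_j(v^iv^j)$. We write $(a,b)^\perp=(-b,a)$. A \emph{shear flow} is a field $V(x\cdot e^\perp)\,e$, where $e$ is a fixed unit vector. It solves \eqref{euler} however rough the profile $V$ is.

We consider the strip $S=\R\times(0,1)$, the half-plane $\R^2_+=\R\times(0,+\infty)$ and the whole plane. In these domains, Hamel and Nadirashvili \cite{HN1,HN2} showed that $C^2$ flows which stay away from stagnation are shear flows, provided they are tangential on the boundary and, in the last two cases, bounded. We determine exactly how much H\"older regularity these theorems require. The threshold is
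$$\alpha_*=7-4\sqrt3=0.07179\ldots,$$
the smaller root of $(1+\alpha)^2=16\alpha$.

We begin with the strip.

\begin{theo}\label{th1}
Let $\alpha_*<\alpha<1$ and let $v\in C^{0,\alpha}_{loc}(\overline S)$ be a flow in $S$. If $v^2=0$ on $\pa S$ and $\inf_S|v|>0$, then $v(x)=(V(x_2),0)$ for some function $V$.
\end{theo}

Apart from the regularity, the assumptions are those of \cite[Theorem~1.1]{HN1}. In particular, neither $v$ nor its local H\"older norms are assumed to be bounded at infinity. The condition $\inf_S|v|>0$ cannot be relaxed to $|v|>0$, even for bounded smooth flows \cite{DR}.

Our second result covers the two other domains.

\begin{theo}\label{th2}
Let $\alpha_*<\alpha<1$, let $\Omega$ be $\R^2_+$ or $\R^2$, and let $v\in C^{0,\alpha}_{loc}(\overline\Omega)$ be a flow in $\Omega$ with $v^2=0$ on $\pa\Omega$ and
\begin{equation}\label{twosided}
0<\inf_\Omega|v|\le\sup_\Omega|v|<+\infty.
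\end{equation}
Then $v$ is a shear flow. If $\Omega=\R^2_+$, it has the form $(V(x_2),0)$.
\end{theo}

\begin{rem}
It was asked in \cite{HN1} whether, in the half-plane, it is enough to assume \eqref{twosided} on each strip $\R\times(0,A)$. The answer is negative. The formula $v^1-iv^2=\exp(\cos(x_1+ix_2))$ defines a smooth potential flow, with $p=-|v|^2/2$, which is not a shear flow. It is tangent to $\{x_2=0\}$, and its speed $\exp(\cos x_1\cosh x_2)$ lies between two positive constants on each of these strips.
\end{rem}

Both theorems fail at the exponent $\alpha_*$, and hence at all smaller ones.

\begin{theo}\label{th3}
For every $\eps>0$ there is a flow $v$ in $\R^2$ which is not a shear flow, which satisfies
$$\|v-(1,0)\|_{C^{0,\alpha_*}(\R^2)}\le\eps,$$
and which coincides with a shear flow $(V(x_2),0)$ outside the disc of center $(0,\frac12)$ and radius $\frac14$.
\end{theo}

Since this disc lies in $S$, the same flow is a counterexample in the three domains.

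Let us compare these statements with earlier ones. Gui, Xie and Xu \cite{GXX} obtained rigidity for bounded continuous $H^1_{loc}$ flows under a restriction on the directions of the velocity. Gui, Wang, Xu and Yang \cite{GWXY} characterized the shear flows among all $C^1$ flows in the strip by the topology of their streamlines. The work closest to ours is that of Gui, Li, Xie and Xu \cite{GLXX}, who proved the theorems of Hamel and Nadirashvili for $v,p\in H^1_{loc}$, assuming \eqref{twosided} in the strip as well. Their result is optimal among the spaces $W^{1,q}_{loc}$, because of the discontinuous vortex $x^\perp/|x|$. Neither of the spaces $H^1_{loc}$ and $C^{0,\alpha}_{loc}$ contains the other. However, all the results just quoted require a full derivative of $v$, whereas Theorems~\ref{th1} and~\ref{th2} require less than a thirteenth of one. When the pressure is assumed to be constant, Tione \cite{T} proved rigidity in the plane for $v\in L^3_{loc}$. On the flexible side, bounded measurable solutions of \eqref{euler} were constructed by convex integration in \cite{CS}, and continuous solutions of some one-dimensional hyperbolic systems in \cite{CVY}.

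Theorems~\ref{th1} and~\ref{th2} will be reduced to a local statement. Near a point where $v\neq0$, we write $v=|v|(\cos\theta,\sin\theta)$ with $\theta$ continuous, and $v=\nabla^\perp u$ with $u\in C^1$. The streamlines are the level curves of $u$. We denote the Bernoulli function by
$$H=p+\tfrac12|v|^2.$$

\begin{theo}\label{th4}
Let $0<\alpha<1$ and let $v\in C^{0,\alpha}_{loc}(\Omega)$ be a flow which does not vanish in the open set $\Omega$.
\begin{itemize}
\item[\rm(i)] If $\alpha>\alpha_*$, then $H$ is constant along each streamline.
\item[\rm(ii)] If $H$ is constant along each streamline, then $p$ and $\theta$ are locally of class $C^{1,\alpha}$, and
\begin{equation}\label{CR}
\nabla p=-|v|^2\,\nabla^\perp\theta.
\end{equation}
\end{itemize}
\end{theo}

The conclusion of (i) is equivalent to the local energy balance $\dv(Hv)=0$. For time-dependent flows, the threshold for conservation of energy is Onsager's exponent $1/3$, see \cite{CET,I} and, in two dimensions, \cite{GR}. For steady planar flows without stagnation points, the threshold for the local balance is $\alpha_*$. Indeed, the proof of Theorem~\ref{th2} uses $\alpha>\alpha_*$ only through (i), so the flows of Theorem~\ref{th3} with $\eps<1$ violate Bernoulli's law.

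The proof of Theorem~\ref{th4} is a bootstrap. Suppose that $p$ and $\theta$ are of class $C^{0,\beta}$. The balance of momentum in thin stream tubes, summed as in the construction of the Young integral \cite{Y,G}, shows that $H$ varies slowly along the streamlines. The variation of $H$ is the source term in an approximate form of \eqref{CR}, and this raises $\beta$ to any exponent below
\begin{equation}\label{gain}
\Gamma(\beta)=\min\Big(\frac{2\alpha}{1+\alpha-2\beta},\ \alpha+\beta\Big).
\end{equation}
The first expression has no fixed point precisely when $\alpha>\alpha_*$. One then gets past $\beta=1/2$, which forces Bernoulli's law.

Theorem~\ref{th3} is proved by an iteration in the tradition of Nash \cite{N} and of De Lellis and Sz\'ekelyhidi \cite{DS}. An error of size $\delta$ and frequency $\lambda$ is first turned into a stress parallel to the streamlines by two oblique waves of amplitude $\delta^{1/2}$. This stress is then removed by a shear oscillation of amplitude $\delta^{1/4}$ and frequency $\lambda_+$, which leaves an error of size about $\delta^{1/4}\lambda/\lambda_+$. This recursion leads to the same quadratic equation for $\alpha$. To reach the endpoint, the amplitudes of the oblique waves are corrected repeatedly, an idea due to K\"all\'en \cite{K}, and the number of corrections grows with the frequency, as in Neishtadt's averaging method \cite{Ne}.

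Section~\ref{sec2} derives Theorems~\ref{th1} and~\ref{th2} from Theorem~\ref{th4}, which is proved in Section~\ref{sec3}. Section~\ref{sec4} contains the proof of Theorem~\ref{th3} and can be read independently.

\section{Proof of Theorems~\ref{th1} and~\ref{th2}, assuming Theorem~\ref{th4}}\label{sec2}

For regular flows, the elliptic equations for $\theta$ and $p$ which follow from \eqref{CR} were exploited in \cite{HN2} and \cite{GLXX} respectively. The reflection below and the treatment of bounded flows follow \cite{GLXX}.

Given a flow in $\R^2_+$ as in Theorem~\ref{th2}, we extend $v^1$ evenly and $v^2$ oddly across the line $\{x_2=0\}$. Given a flow in $S$ as in Theorem~\ref{th1}, we do so successively across all the lines $\{x_2=k\}$, $k\in\mathbb Z$.

\begin{lem}\label{reflect}
The extension is a $C^{0,\alpha}_{loc}$ flow in $\R^2$, and its pressure is even with respect to each line of reflection.
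\end{lem}

\begin{proof}
Since $v^2$ vanishes on these lines, the extension is of class $C^{0,\alpha}_{loc}$ and divergence free. A pressure exists if and only if $v\otimes v$ is orthogonal to all the matrices $\nabla\nabla^\perp\zeta$, that is,
\begin{equation}\label{weak}
\int v^1v^2\,(\pa_{11}\zeta-\pa_{22}\zeta)+\big((v^2)^2-(v^1)^2\big)\,\pa_{12}\zeta=0\quad\text{for all }\zeta\in C^\infty_c(\R^2).
\end{equation}
This holds if the support of $\zeta$ avoids the lines. By a partition of unity, it suffices to consider one line, say $\{x_2=0\}$, and $\zeta$ supported in $\{|x_2|<1\}$. The even part of $\zeta$ in $x_2$ contributes nothing, so let $\zeta$ be odd. We may replace $\zeta$ by $\zeta^\eps=\chi(x_2/\eps)\zeta$, where $\chi\in C_c^\infty(\R)$ equals $1$ near $0$. The support of $\zeta^\eps$ has area $O(\eps)$. On it, $\pa_{11}\zeta^\eps$ and $\pa_{12}\zeta^\eps$ are $O(1)$, $\pa_{22}\zeta^\eps=O(1/\eps)$ and $v^2=O(\eps^\alpha)$. Letting $\eps\to0$ gives \eqref{weak}.

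The reflected pressure is a pressure for the same flow. It therefore differs from $p$ by a constant, which is zero on the line.
\end{proof}

\begin{lem}\label{connected}
If $u\in C^1(\R^2)$ and $\inf|\nabla u|>0$, then every level set of $u$ is connected.
\end{lem}

\begin{proof}
Choose a smooth vector field $Y$ with $|Y-\nabla u/|\nabla u||\le1/2$. It is bounded, and $Y\cdot\nabla u\ge\frac12\inf|\nabla u|$. Its trajectories are thus global, and each of them crosses a given level set exactly once, transversally. Sending a point to the crossing point of its trajectory maps $\R^2$ continuously onto that level set.
\end{proof}

\begin{lem}\label{liouville}
Let $v\in C^{0,\alpha}_{loc}(\R^2)$ be a flow with $\alpha_*<\alpha<1$ and $\inf|v|>0$. If $p$ is bounded from above, or if $v$ is bounded, then $v$ is a shear flow.
\end{lem}

\begin{proof}
Set $a=|v|^{-2}$, a bounded function. By Theorem~\ref{th4}, $p\in C^1(\R^2)$ and $\dv(a\nabla p)=0$. We show that $p$ is constant.

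Suppose that $p\le M$, and let $w=M+1-p$. Testing the equation with $\chi^2/w$, where $\chi$ is Lipschitz and compactly supported, gives
$$\int a\chi^2|\nabla\log w|^2\le4\int a|\nabla\chi|^2.$$
With logarithmic cutoffs equal to $1$ on larger and larger discs, the right-hand side tends to $0$. Hence $p$ is constant.

Suppose now that $v$ is bounded, so that $\inf a>0$. Caccioppoli's inequality reads
$$\int_{B_R}|\nabla p|^2\le\frac C{R^2}\inf_{c\in\R}\int_{B_{2R}\setminus B_R}|p-c|^2.$$
By \eqref{euler} and the Ne\v cas inequality, whose constant is invariant under dilations, $\inf_c\|p-c\|_{L^2(B_{2R})}\le C\|v\otimes v\|_{L^2(B_{2R})}\le CR$. Hence $\nabla p\in L^2(\R^2)$. Poincar\'e's inequality in the annulus then gives $\int_{B_R}|\nabla p|^2\le C\int_{B_{2R}\setminus B_R}|\nabla p|^2\to0$ as $R\to+\infty$. Again $p$ is constant.

By \eqref{CR}, $v=|v|\,e$ for a constant unit vector $e$. Then $\dv v=0$ means that $|v|$ is invariant in the direction $e$.
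\end{proof}

\begin{proof}[End of the proof of Theorems~\ref{th1} and~\ref{th2}]
Theorem~\ref{th2} follows from Lemmas~\ref{reflect} and~\ref{liouville}. When there is a boundary, the condition $v^2=0$ on it forces the shear flow to be horizontal.

For Theorem~\ref{th1}, extend $v$ to the plane and write $v=\nabla^\perp u$ with $u(0)=0$. The line $\{x_2=0\}$ is open and closed in the level set $\{u=0\}$, so it is the whole of it by Lemma~\ref{connected}. Hence $c:=u(0,1)\neq0$. By symmetry, $u(0,k)=kc$ for all $k\in\mathbb Z$, and so every level set of $u$ meets the axis $\{x_1=0\}$. By Lemma~\ref{connected} and Theorem~\ref{th4}(i), $H$ is constant on each level set. On the axis, $H$ is continuous and $2$-periodic. Therefore $H$ is bounded in $\R^2$. Since $p\le H$, Lemma~\ref{liouville} applies.
\end{proof}

\section{Proof of Theorem~\ref{th4}}\label{sec3}

The statement is local. Using the invariances of \eqref{euler}, we work near the origin and assume that $v(0)=(1,0)$, $p(0)=0$ and $\theta(0)=0$. We restrict ourselves to a neighborhood in which $|v-(1,0)|\le1/10$ and $|p|\le1/10$, and we write
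$$q=|v|,\qquad e=v/q=(\cos\theta,\sin\theta).$$
Let $v=\nabla^\perp u$ with $u(0)=0$. The functions $t=x_1$ and $s=-u(x)$ are $C^{1,\alpha}$ coordinates near the origin, with
\begin{equation}\label{coord}
dt\,ds=v^1\,dx,\qquad v\cdot\nabla=v^1\,\pa_t.
\end{equation}
A function is denoted by the same letter in both systems of coordinates. Our goal in (i) is to show that
$$D_{t,t'}(s):=H(t',s)-H(t,s)$$
vanishes identically.

For an interval $I$ of the variable $s$, let $\av g_I$ be the mean of $g$ over $I$, and let
$$\|g\|_I=|I|^{-\alpha}\sup_I|g|+[g]_{C^{0,\alpha}(I)}.$$
All estimates in this section are meant for small $r>0$, and for points and intervals in some neighborhood of the origin. This neighborhood will be reduced finitely many times. The constants $C$ may depend on the flow and on the exponents, but not on $r$, the points or the intervals. We shall improve the exponent in the following two properties.
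\begin{itemize}
\item[$\cA(\beta)$:] The functions $p$ and $\theta$ are of class $C^{0,\beta}$ near the origin.
\item[$\cB(\beta)$:] Whenever $|t'-t|\le r$, $|I|\le r$ and $g\in C^{0,\alpha}(I)$,
$$\sup_I|D_{t,t'}|^2\le Cr^\beta\quad\text{and}\quad|\av{g\,D_{t,t'}}_I|\le Cr^\beta\|g\|_I.$$
\end{itemize}
Both hold for $\beta=\alpha$, because $p$, $\theta$ and $H$ are of class $C^{0,\alpha}$.

For $|c|\le1/10$ we have $H-c\ge1/5$, and we set
$$h_c=\sqrt{2(H-c)}.$$
The first lemma expresses the balance of momentum in a short piece of a stream tube.

\begin{lem}\label{tube}
Assume $\cA(\beta)$. Let $I$ have length $\ell$ and center $s_I$, let $|t'-t|\le\ell$, and let $c=p(t,s_I)$. Then
$$\big|\av{h_c(t',\cdot)}_I-\av{h_c(t,\cdot)}_I\big|\le C\ell^{2\beta}.$$
\end{lem}

\begin{proof}
Let $e_0=e(t,s_I)$. In the rectangle $[t,t']\times I$, both $p-c$ and $e-e_0$ are $O(\ell^\beta)$, and $e\cdot e_0=1+O(\ell^{2\beta})$. By \eqref{euler}, the continuous field
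$$X=(v\cdot e_0)\,v+(p-c)\,e_0$$
is divergence free. It is thus the rotated gradient of a $C^1$ function, and its flux across any closed piecewise $C^1$ curve is zero.

In the variables $x$, the rectangle is bounded by two arcs of streamlines and two vertical segments. On the arcs, $X\cdot e^\perp=(p-c)\,e_0\cdot e^\perp=O(\ell^{2\beta})$, so the flux across them is $O(\ell^{1+2\beta})$. The flux across a vertical segment is $\int_IX^1/v^1\,ds$, and
$$\frac{X^1}{v^1}=q\,e\cdot e_0+\frac{p-c}q\,\frac{e_0^1}{e^1}=q+\frac{p-c}q+O(\ell^{2\beta})=\sqrt{q^2+2(p-c)}+O(\ell^{2\beta})=h_c+O(\ell^{2\beta}).$$
Dividing the balance of fluxes by $\ell$ proves the lemma.
\end{proof}

To follow a tube over a longer distance, we have to take into account that $c$ changes from one piece to the next.

\begin{lem}\label{long}
Assume $\cA(\beta)$ and $\cB(\beta)$, with $\alpha\le\beta<1$. If $\beta<1/2$, then
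\begin{equation}\label{mean}
|\av{D_{t,t'}}_I|\le C\big(r\,|I|^{2\beta-1}+r^\beta\big)\quad\text{whenever }|t'-t|\le r\text{ and }|I|\le r.
\end{equation}
If $\beta>1/2$, then $H$ is independent of $t$ near the origin.
\end{lem}

\begin{proof}
Fix $I$, of length $\ell$ and center $s_I$. Means and covariances are taken over $I$, at fixed $t$. Define
$$\nu(t,c)=\tfrac12\Cov(h_c,h_c),\qquad m(t,c)=c+\tfrac12\av{h_c}^2=\av H-\nu(t,c).$$
Note that $0\le\nu\le C\ell^{2\alpha}$ and $\pa_c\nu=-\Cov(h_c,1/h_c)$. We claim that
\begin{equation}\label{variance}
|\nu(t',c)-\nu(t,c)|+|\pa_c\nu(t',c)-\pa_c\nu(t,c)|\le Cr^\beta\quad\text{if }|t'-t|\le r\text{ and }\ell\le r.
\end{equation}
Indeed, let $f_1$ and $f_2$ be among the functions $y\mapsto(2(y-c))^{\pm1/2}$. By Taylor's formula and the first half of $\cB(\beta)$, the increment of $\Cov(f_1(H),f_2(H))$ between $t$ and $t'$ equals $\av{g\,D_{t,t'}}+O(r^\beta)$, where
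$$g=f_1'(H)\big(f_2(H)-\av{f_2(H)}\big)+f_2'(H)\big(f_1(H)-\av{f_1(H)}\big)$$
is evaluated at $t$. Since $\|g\|_I\le C$, the second half of $\cB(\beta)$ gives \eqref{variance}.

Now put $c(t)=p(t,s_I)$ and, for $t\le t'$,
$$\Xi(t,t')=m(t',c(t))-m(t,c(t)).$$
By Lemma~\ref{tube}, $|\Xi(t,t')|\le C\ell^{2\beta}$ if $t'-t\le\ell$. If $[t_1,t_3]$ has midpoint $t_2$ and length $d\ge\ell$, then $\cA(\beta)$ and \eqref{variance}, with $r=d$, give
$$\big|\Xi(t_1,t_3)-\Xi(t_1,t_2)-\Xi(t_2,t_3)\big|=\Big|\int_{c(t_1)}^{c(t_2)}\big(\pa_c\nu(t_3,c)-\pa_c\nu(t_2,c)\big)\,dc\Big|\le Cd^{2\beta}.$$
Let $0\le t'-t\le r$ and $\ell\le r$. Let $n\ge0$ be the least integer with $2^{-n}(t'-t)\le\ell$, so that $2^n\le2r/\ell$. Bisecting $[t,t']$ $n$ times, we obtain, for $\beta\neq1/2$,
$$|\Xi(t,t')|\le C2^n\ell^{2\beta}+C\sum_{k=0}^{n-1}2^k(2^{-k}r)^{2\beta}\le C\big(r\ell^{2\beta-1}+r^{2\beta}\big).$$
Finally,
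$$\av{D_{t,t'}}=\Xi(t,t')+\nu(t',c(t))-\nu(t,c(t)).$$
If $\beta<1/2$, then \eqref{mean} follows from \eqref{variance}. If $\beta>1/2$, we let $I$ shrink to a point $s$ and get $|D_{t,t'}(s)|\le C|t'-t|^{2\beta}$. As $2\beta>1$, this implies $\pa_tH=0$.
\end{proof}

The next two lemmas improve $\cB$ and $\cA$ in turn. Recall the definition \eqref{gain} of $\Gamma$.

\begin{lem}\label{improveB}
If $\cA(\beta)$ and $\cB(\beta)$ hold with $\alpha\le\beta<1/2$, then $\cB(\beta')$ holds for all $\beta'\in(0,\Gamma(\beta))$.
\end{lem}

\begin{proof}
Let $|t'-t|\le r$ and $D=D_{t,t'}$. Set
$$\ell_*=r^{1/(1+\alpha-2\beta)},\quad\text{so that }\ \ell_*\le r\ \text{ and }\ r\ell_*^{2\beta-1}=\ell_*^\alpha.$$
The function $D$ is bounded in $C^{0,\alpha}$. Comparing it with its means on intervals of length $\ell_*$ and using \eqref{mean}, we find
\begin{equation}\label{supD}
|D|\le C(\ell_*^\alpha+r^\beta).
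\end{equation}
Hence $|D|^2\le Cr^{\Gamma(\beta)}$.

Let now $|I|\le r$ and $\|g\|_I\le1$. For $k\ge0$, divide $I$ into $2^k$ intervals of length $\ell_k=2^{-k}|I|$, and let $g_k$ be equal on each of them to the mean of $g$. Put $g_{-1}=0$. Then $g_k-g_{k-1}$ is constant on each of these intervals and bounded by $C\ell_k^\alpha$. Let $n$ be the largest integer with $\ell_n\ge\ell_*$, or $n=-1$ if $|I|<\ell_*$. Then $|g-g_n|\le C\ell_*^\alpha$, and \eqref{mean} and \eqref{supD} yield
$$|\av{gD}_I|\le C\sum_{k=0}^n\ell_k^\alpha\big(r\ell_k^{2\beta-1}+r^\beta\big)+C\ell_*^\alpha(\ell_*^\alpha+r^\beta).$$
The function $\ell\mapsto r\ell^{\alpha+2\beta-1}$ is monotone, so on $[\ell_*,r]$ it is at most $\ell_*^{2\alpha}+r^{\alpha+2\beta}$. Each term is therefore at most $Cr^{\Gamma(\beta)}$, and there are at most $C|\log r|$ terms.
\end{proof}

\begin{lem}\label{improveA}
Assume $\cA(\beta)$ and $\cB(\beta')$, where $\alpha\le\beta\le1$, $0<\beta'\le\alpha+\beta$ and $\beta'\neq1$. Then, for $z$ near the origin and $\varphi\in C_c^\infty(B_r(z))$ with $r|\nabla\varphi|+r^2|\nabla^2\varphi|\le1$,
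\begin{equation}\label{approxCR}
\Big|\int\big(p\,\nabla\varphi+|v(z)|^2\,\theta\,\nabla^\perp\varphi\big)\,dx\Big|\le Cr^{1+\beta'}.
\end{equation}
Moreover, near the origin, $p$ and $\theta$ are of class $C^{0,\beta'}$ if $\beta'<1$, and of class $C^{1,\beta'-1}$ if $\beta'>1$.
\end{lem}

\begin{proof}
Write $q_0=q(z)$, $e_0=e(z)$, $P=p-p(z)$ and $\Theta=\theta-\theta(z)$. In $B_r(z)$ we have $P,\Theta=O(r^\beta)$ and $q-q_0=O(r^\alpha)$. By \eqref{euler}, the following two fields are divergence free:
\begin{align*}
(v\cdot e_0^\perp)\,v+Pe_0^\perp&=Pe_0^\perp+q_0^2\,\Theta\,e_0+O(r^{\alpha+\beta}),\\
(v\cdot e_0)\,v+Pe_0-2q_0v+q_0^2e_0&=Pe_0-q_0^2\,\Theta\,e_0^\perp+(q-q_0)^2e+O(r^{2\beta}).
\end{align*}
Let $h=h_{p(z)}=q+O(r^\beta)$. Define the smooth function $f$ by $f(H)=(h-q_0)^2/h$, that is, by substituting $\sqrt{2(y-p(z))}$ for $h$. Then $f'(H(z))=0$, and
$$(q-q_0)^2e=\frac{(q-q_0)^2}q\,v=f(H)\,v+O(r^{\alpha+\beta}).$$
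The components of the integral in \eqref{approxCR} along $e_0^\perp$ and $e_0$ are
$$\int(Pe_0^\perp+q_0^2\,\Theta\,e_0)\cdot\nabla\varphi\quad\text{and}\quad\int(Pe_0-q_0^2\,\Theta\,e_0^\perp)\cdot\nabla\varphi.$$
Testing the two fields with $\nabla\varphi$, we see that \eqref{approxCR} reduces to the bound
\begin{equation}\label{source}
\Big|\int f(H)\,v\cdot\nabla\varphi\,dx\Big|\le Cr^{1+\beta'}.
\end{equation}

Let $(t_0,s_0)$ be the coordinates of $z$. The support of $\varphi$ lies in $\{|t-t_0|\le r\}\times I$, where $I$ has center $s_0$ and length $Cr$. By \eqref{coord}, and since $\int\pa_t\varphi\,dt=0$, the integral in \eqref{source} equals
$$\iint\big(f(H(t,s))-f(H(t_0,s))\big)\,\pa_t\varphi\,ds\,dt=\iint\big(f'(H(t_0,s))\,D_{t_0,t}(s)+O(r^{\beta'})\big)\,\pa_t\varphi\,ds\,dt.$$
The function $r\,\pa_t\varphi=r\,v\cdot\nabla\varphi/v^1$ is bounded, and its $C^{0,\alpha}$ seminorm is $O(r^{-\alpha})$. On $I$, the function $f'(H(t_0,\cdot))$ is $O(r^\alpha)$ and has bounded seminorm. Their product $g$ thus satisfies $\|g\|_I\le C$ for each $t$. Now $\cB(\beta')$, at the scale $Cr$, gives \eqref{source}, and hence \eqref{approxCR}.

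Fix $\psi_0\in C_c^\infty(B_1)$ and let $\psi=\psi_0((\cdot-z)/r)$. Applying \eqref{approxCR} to constant multiples of $r\pa_1\psi$ and $r\pa_2\psi$, and combining the components, we get
\begin{equation}\label{laplace}
\Big|\int p\,\Delta\psi\Big|+\Big|\int\theta\,\Delta\psi\Big|\le C(\psi_0)\,r^{\beta'}.
\end{equation}
Let $\eta\in C^\infty_c(B_1)$ be a radial mollifier and $\eta_r=r^{-2}\eta(\cdot/r)$. Since $\eta-\eta_{1/2}$ is radial with integral zero, it is the Laplacian of some $\psi_0\in C_c^\infty(B_1)$. Applying \eqref{laplace} to $\psi_0$ and its derivatives, we obtain near the origin
$$|\nabla^k(w*\eta_r-w*\eta_{r/2})|\le Cr^{\beta'-k}\qquad\text{for }w\in\{p,\theta\}\text{ and }k=0,1,2.$$
As $\beta'\in(0,2)\setminus\{1\}$, the usual summation over dyadic values of $r$ gives the stated regularity.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{th4}]
(i) We may assume that $\alpha_*<\alpha<1/2$. We have
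$$\frac{2\alpha}{1+\alpha-2\beta}-\beta=\frac{2\beta^2-(1+\alpha)\beta+2\alpha}{1+\alpha-2\beta},$$
and the discriminant $(1+\alpha)^2-16\alpha$ of the numerator is negative. Hence $\Gamma(\beta)-\beta$ has a positive lower bound on $[\alpha,1/2]$. By Lemmas~\ref{improveB} and~\ref{improveA}, if $\cA(\beta)$ and $\cB(\beta)$ hold with $\alpha\le\beta<1/2$, then they hold for every exponent in $(\beta,\Gamma(\beta))$. Starting from $\beta=\alpha$ and avoiding the value $1/2$, we reach an exponent in $(1/2,1)$ in finitely many steps. By Lemma~\ref{long}, $H$ is locally constant along the streamlines, which proves (i).

(ii) Now $D_{t,t'}=0$, so $\cB(\beta')$ holds for all $\beta'$, whatever the value of $\alpha$. Finitely many applications of Lemma~\ref{improveA} give $\cA(1)$. One more, with $\beta=1$ and $\beta'=1+\alpha$, shows that $p,\theta\in C^{1,\alpha}$ near the origin. In \eqref{approxCR}, take $\varphi=\varphi_0((\cdot-z)/r)$ with $\int\varphi_0\neq0$. Integrating by parts, dividing by $r^2$ and letting $r\to0$, we obtain \eqref{CR} at $z$.
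\end{proof}

\section{Proof of Theorem~\ref{th3}}\label{sec4}

We perturb the constant field $(-1,1)$ and change coordinates at the end. In this section, $C$ denotes absolute constants. We look for two functions $u$ and $\Phi$ on $\R^2$ such that
\begin{equation}\label{airy}
\nabla^2\Phi=\nabla u\otimes\nabla u+p\,\mathrm{Id}
\end{equation}
for some function $p$. Then $v=\nabla^\perp u$ is a flow, because $v\otimes v+p\,\mathrm{Id}=\cof\nabla^2\Phi$ is divergence free. The unperturbed solution is
$$u^0=x_1+x_2,\qquad\Phi^0=\tfrac12(x_1+x_2)^2.$$
When $\nabla u$ is close to $(1,1)$, we measure the error in \eqref{airy} by
$$\rho(u,\Phi)=\frac{\pa_{12}\Phi}{\pa_1u\,\pa_2u}-1,\qquad\kappa(u,\Phi)=\pa_{11}\Phi-\pa_{22}\Phi-\pa_{12}\Phi\;G(\nabla u),$$
where $G(\xi)=\xi_1/\xi_2-\xi_2/\xi_1$. If $\equiv$ denotes equality up to a scalar function times $\mathrm{Id}$, these quantities are characterized by
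\begin{equation}\label{decomp}
\nabla^2\Phi\equiv(1+\rho)\,\nabla u\otimes\nabla u+\kappa\,\mathrm{diag}(1,0).
\end{equation}
Notice that $\kappa=0$ wherever $u$ and $\Phi$ are functions of $x_1+x_2$.

For a smooth function $f$ on $\R^2$ or $\R^3$ and for $\lambda>0$, we use the Gevrey norm
$$\|f\|_\lambda=\sum_\gamma\frac{\sup|\pa^\gamma f|}{\lambda^{|\gamma|}(\gamma!)^2},$$
which is nonincreasing in $\lambda$. For vectors and matrices we add the norms of the entries. We also set
$$[u,\Phi]_\lambda=\|\nabla u\|_\lambda+\|\nabla^2\Phi\|_\lambda,\qquad Q_R=[-R,R]^2.$$

\begin{lem}\label{norms}
The following properties hold.
\begin{itemize}
\item[\rm(a)] $\|fg\|_\lambda\le\|f\|_\lambda\|g\|_\lambda$. If $F$ is analytic near a point $\xi$, then $f\mapsto F(f)$ is bounded and Lipschitz for $\|\cdot\|_\lambda$ on a ball around the constant $\xi$, with radius and bounds independent of $\lambda$.
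\item[\rm(b)] $\|\nabla f\|_{(1+\eta)\lambda}\le C\eta^{-2}\lambda\|f\|_\lambda$ for $0<\eta\le1$.
\item[\rm(c)] If $f$ is complex valued, $|e^f|\le1$ and $\|\nabla f\|_\lambda\le\lambda/2$, then $\|e^f\|_\lambda\le2$.
\item[\rm(d)] If $f(x)=F(x,Kx_1)$ with $K\ge1$, then $\|f\|_{K\lambda}\le\|F\|_\lambda$.
\item[\rm(e)] For $R,d>0$ there is $\zeta:\R^2\to[0,1]$, equal to $1$ on $Q_R$ and supported in $Q_{R+d}$, with $\|\zeta\|_{C/d}\le C$.
\item[\rm(f)] $\|f\|_{C^{0,\alpha_*}}\le C\lambda^{\alpha_*}\|f\|_\lambda$ for $\lambda\ge1$.
\end{itemize}
\end{lem}

\begin{proof}
The product estimate and (d) follow from Leibniz's rule, the chain rule and the inequality $\binom nk(n!)^{-2}\le(k!\,(n-k)!)^{-2}$. The rest of (a) follows by summing power series. For (b), use $(k+1)^2(1+\eta)^{-k}\le C\eta^{-2}$. For (c), let $S_n<\infty$ be the part of the sum defining $\|e^f\|_\lambda$ with $|\gamma|\le n$. Since $\nabla e^f=e^f\nabla f$, we have $S_n\le1+\lambda^{-1}\|\nabla f\|_\lambda S_n$, whence $S_n\le2$. The cutoffs in (e) are built in the usual way from $e^{-1/t}$, which is of Gevrey class $2$. Finally, (f) is interpolation between $f$ and $\nabla f$.
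\end{proof}

In particular, if $\eps_0$ is small, then $\rho$ and $\kappa$ are Lipschitz, from $[\cdot,\cdot]_\lambda$ to $\|\cdot\|_\lambda$, on the set $[u-u^0,\Phi-\Phi^0]_\lambda\le2\eps_0$. The next lemma shows that one oblique wave can change $\kappa$ by a prescribed amount, with an exponentially small error.

\begin{lem}\label{wave}
There are absolute constants $\eps_0\in(0,1)$, as small as above, and $C_0\ge1$ with the following property. Let $\lambda>0$, let $N\ge1$ be an integer, and set $K=C_0N^4$ and $\mu=16K\lambda$. Suppose that $u$, $\Phi$, $g$ and $\omega>0$ satisfy
$$[u-u^0,\Phi-\Phi^0]_\lambda\le\eps_0,\qquad\|g-1\|_\lambda\le\eps_0,\qquad\|\omega\|_\lambda\le K^{-1},\qquad\|\nabla\log\omega\|_\lambda\le\lambda.$$
Then, for either choice of sign, there are functions $U$ and $Z$ with $\|U\|_\mu+\|Z\|_\mu\le C$ such that
$$\big\|\kappa(u+\mu^{-1}\omega U,\ \Phi+\mu^{-2}\omega Z)-\kappa(u,\Phi)\mp\tfrac12\omega^2g\big\|_\mu\le C2^{-N}.$$
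\end{lem}

\begin{proof}
Replacing $u$ and $\Phi$ by $\lambda u(\cdot/\lambda)$ and $\lambda^2\Phi(\cdot/\lambda)$, we may assume that $\lambda=1$. Exchanging $x_1$ and $x_2$ changes the sign of $\kappa$, so it suffices to increase $\kappa$ by $\frac12\omega^2g$. We try
$$u'=u+K^{-1}\omega\,a(x)\sin(Kx_1),\qquad\Phi'=\Phi+K^{-2}\omega\,\Psi(x,Kx_1).$$
The unknown is $X=(a,\Psi)$, where $\Psi(x,\phi)$ is $2\pi$-periodic in $\phi$ with mean zero. In this proof, $\av\cdot$ is the mean in $\phi$. Let
$$\cD_1=\pa_\phi+K^{-1}(\pa_1+\pa_1\log\omega),\qquad\cD_2=K^{-1}(\pa_2+\pa_2\log\omega),\qquad W=(\cD_1,\cD_2)(a\sin\phi).$$
At $\phi=Kx_1$ we have $\nabla u'=\nabla u+\omega W$ and $\pa_{ij}\Phi'=\pa_{ij}\Phi+\omega\,\cD_i\cD_j\Psi$. By Taylor's formula,
$$G(\nabla u')=G(\nabla u)+\omega\,\nabla G(\nabla u)\cdot W+\omega^2T,\qquad T=\int_0^1(1-\tau)\,\nabla^2G(\nabla u+\tau\omega W)(W,W)\,d\tau.$$
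Hence $\kappa(u',\Phi')-\kappa(u,\Phi)=\omega\cL+\omega^2\cQ$, where
\begin{align*}
\cL&=\big(\cD_1^2-\cD_2^2-G(\nabla u)\,\cD_1\cD_2\big)\Psi-\pa_{12}\Phi\;\nabla G(\nabla u)\cdot W,\\
\cQ&=-\pa_{12}\Phi\;T-\big(\nabla G(\nabla u)\cdot W+\omega T\big)\,\cD_1\cD_2\Psi.
\end{align*}
Observe that $\av\cL=0$. The coefficients
$$A=-\tfrac12\,\pa_{12}\Phi\;\pa_{\xi_1}^2G(\nabla u)=\frac{\pa_{12}\Phi\;\pa_2u}{(\pa_1u)^3},\qquad A'=\pa_{12}\Phi\;\pa_{\xi_1}G(\nabla u)$$
satisfy $\|A-1\|_1+\|A'-2\|_1\le C\eps_0$. Define the remainders
$$E_1(X)=2\av\cQ-Aa^2,\qquad E_2(X)=\cL+\omega(\cQ-\av\cQ)-\pa_\phi^2\Psi+A'a\cos\phi.$$
Then $E_1$ is independent of $\phi$, $\av{E_2}=0$, and
\begin{equation}\label{kappa}
\kappa(u',\Phi')-\kappa(u,\Phi)=\tfrac12\omega^2\big(Aa^2+E_1(X)\big)+\omega\big(\pa_\phi^2\Psi-A'a\cos\phi+E_2(X)\big).
\end{equation}

Let $\sigma_j=(1+1/N)^{2j}$, so that $1\le\sigma_j\le16$ for $0\le j\le N+1$. Fix $j\le N$. By Lemma~\ref{norms}(a) and (b) with $\eta=1/N$, the three linear maps
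\begin{equation}\label{small}
X\mapsto W-(a\cos\phi,0),\qquad X\mapsto(\cD_1^2-\cD_2^2-\pa_\phi^2)\Psi,\qquad X\mapsto\cD_1\cD_2\Psi
\end{equation}
have norm at most $CN^4/K=C/C_0$ from $\|\cdot\|_{\sigma_j}$ to $\|\cdot\|_{\sigma_{j+1}}$. Also $\|\omega\|_1\le1/C_0$. If $\omega$ and the three quantities in \eqref{small} are replaced by zero, then $\cL$ becomes $\pa_\phi^2\Psi-A'a\cos\phi$ and $\cQ$ becomes $Aa^2\cos^2\phi$, so that $E_1$ and $E_2$ vanish. Thus Lemma~\ref{norms}(a) shows that, for $C_0$ large, for $i=1,2$, and for $X,Y$ of norm at most $10$ in $\|\cdot\|_{\sigma_j}$,
\begin{equation}\label{contract}
\|E_i(X)\|_{\sigma_{j+1}}\le\frac C{C_0},\qquad\|E_i(X)-E_i(Y)\|_{\sigma_{j+1}}\le\frac C{C_0}\,\|X-Y\|_{\sigma_j}.
\end{equation}

Starting from $X_0=0$, define $X_{j+1}=(a_{j+1},\Psi_{j+1})$ by
$$a_{j+1}=\sqrt{\frac{g-E_1(X_j)}A},\qquad\Psi_{j+1}=-A'a_{j+1}\cos\phi-\pa_\phi^{-2}E_2(X_j).$$
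Here $\pa_\phi^{-2}$ acts on functions of mean zero. It is a convolution in $\phi$ with a bounded kernel, and so it is bounded in all our norms. Recall that $\|\cos\phi\|_1<3$. If $\eps_0$ is small and $C_0$ is large, then \eqref{contract} shows by induction that $X_j$ is close to $(1,-2\cos\phi)$ in $\|\cdot\|_{\sigma_j}$ for $1\le j\le N+1$, and in particular $\|X_j\|_{\sigma_j}\le10$. It also gives
$$\|X_{j+1}-X_j\|_{\sigma_{j+1}}\le\tfrac12\|X_j-X_{j-1}\|_{\sigma_j}\qquad(1\le j\le N).$$
For $X=X_N$, the right-hand side of \eqref{kappa} equals
$$\tfrac12\omega^2g+\tfrac12\omega^2\big(E_1(X_N)-E_1(X_{N-1})\big)+\omega\big(E_2(X_N)-E_2(X_{N-1})\big).$$
The last two terms are $O(2^{-N})$ in $\|\cdot\|_{16}$. By Lemma~\ref{norms}(d), the functions $U=16\,a_N\sin(Kx_1)$ and $Z=256\,\Psi_N(x,Kx_1)$ have the required properties.
\end{proof}

We now fix the parameters of the iteration. Let $b=1+\sqrt3/2$, which lies in $(3/2,2)$. One checks that $8\alpha_*b=1+\alpha_*$ and $4\alpha_*b^2=1$, that is,
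\begin{equation}\label{double}
4\alpha_*y^2-(1+\alpha_*)y+1=4\alpha_*(y-b)^2\quad\text{for all }y.
\end{equation}
Set
$$\lambda_n=\exp\big(b^n-(3/2)^n\big),\qquad\delta_n=n^{-8}\lambda_{n+1}^{-4\alpha_*},\qquad R_n=2-2^{-n}.$$
The sequences $1/\lambda_n$, $\lambda_n/\lambda_{n+1}$ and $\delta_n$ tend to zero faster than any geometric sequence. By \eqref{double}, with $y=b$ and $y=3/2$,
\begin{equation}\label{room}
\lambda_n\,\lambda_{n+1}^{-1-\alpha_*}\,\lambda_{n+2}^{4\alpha_*}=\exp\big(-4\alpha_*(b-3/2)^2(3/2)^n\big).
\end{equation}
We say that a smooth pair $(u,\Phi)$ is \emph{$n$-admissible} if
\begin{gather}
[u-u^0,\Phi-\Phi^0]_{\lambda_n}\le\eps_0/2,\label{adm1}\\
\|\rho(u,\Phi)\|_{\lambda_n}+\|\kappa(u,\Phi)\|_{\lambda_n}\le\delta_n,\label{adm2}\\
\text{$u$ and $\Phi$ coincide outside $Q_{R_n}$ with functions of $x_1+x_2$.}\label{adm3}
\end{gather}
In the next two lemmas, $n$ is larger than an absolute constant and $(u,\Phi)$ is $n$-admissible. The first one almost removes $\kappa$, at the price of increasing $\rho$.

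\begin{lem}\label{step1}
There are $\mu\in[\lambda_n,C\,256^n\lambda_n]$ and a pair $(\tilde u,\tilde\Phi)$, equal to $(u,\Phi)$ outside $Q_{R_{n+1}}$, such that $|\tilde u-u|\le C/\lambda_n$ and, for an absolute constant $C_1$,
$$[\tilde u-u,\tilde\Phi-\Phi]_\mu+\|\rho(\tilde u,\tilde\Phi)\|_\mu\le C_1\delta_n^{1/2},\qquad\|\kappa(\tilde u,\tilde\Phi)\|_\mu\le C/\lambda_{n+1}.$$
\end{lem}

\begin{proof}
Take $N=2^{n+2}$ and $K=C_0N^4$. Then $2^{-N}\le1/\lambda_{n+1}$. With $d=2^{-n-2}$, Lemma~\ref{norms}(e) provides cutoffs $\zeta_1$ and $\zeta_2$ such that $\zeta_1=1$ on $Q_{R_n}$, $\zeta_2=1$ on the square $Q_{R_n+d}$, which contains the support of $\zeta_1$, and $\zeta_2$ is supported in $Q_{R_{n+1}}$. Put
$$\omega_0=\sqrt{2\delta_n/\eps_0},\qquad\omega=\omega_0\,e^{-N(1-\zeta_1)},\qquad g=1-2\kappa(u,\Phi)/\omega_0^2.$$
For large $n$ we have $\|\nabla\log\omega\|_{\lambda_n}\le CN2^n\le\lambda_n/2$. Hence $\|\omega\|_{\lambda_n}\le2\omega_0\le1/K$, by Lemma~\ref{norms}(c). Moreover $\|g-1\|_{\lambda_n}\le\eps_0$. By \eqref{adm3}, $\omega=\omega_0$ on the support of $\kappa(u,\Phi)$, and so
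$$\kappa(u,\Phi)+\tfrac12\omega^2g=\tfrac12\omega^2.$$

We apply Lemma~\ref{wave} with $\lambda=\lambda_n$, $\mu_1=16K\lambda_n$, and the sign which increases $\kappa$. By Lemma~\ref{norms}(b), the resulting pair is within $C\delta_n^{1/2}$ of $(u,\Phi)$ for $[\cdot,\cdot]_{4\mu_1}$. We can therefore apply Lemma~\ref{wave} to it, with $\lambda=4\mu_1$, $\mu_2=64K\mu_1$, the same $\omega$, $g=1$ and the opposite sign. We obtain
$$u''=u+\omega\big(\mu_1^{-1}U_1+\mu_2^{-1}U_2\big),\qquad\Phi''=\Phi+\omega\big(\mu_1^{-2}Z_1+\mu_2^{-2}Z_2\big),$$
with $\|U_i\|_{\mu_i}+\|Z_i\|_{\mu_i}\le C$ and $\|\kappa(u'',\Phi'')\|_{\mu_2}\le C2^{-N}$.

Define $\mu=4\mu_2$, $\tilde u=u+\zeta_2(u''-u)$ and $\tilde\Phi=\Phi+\zeta_2(\Phi''-\Phi)$. Applying Lemma~\ref{norms}(b) to the two waves separately, we have for any function $w$
$$[w(u''-u),\,w(\Phi''-\Phi)]_\mu\le C\|w\omega\|_{\lambda_n}.$$
For $w=\zeta_2$, this gives $[\tilde u-u,\tilde\Phi-\Phi]_\mu\le C\delta_n^{1/2}$. For $w=1-\zeta_2$ we have $w\omega=\omega_0e^{-N}w$, and so $[u''-\tilde u,\Phi''-\tilde\Phi]_\mu\le C2^{-N}$. The bounds on $\rho$ and $\kappa$ follow from their Lipschitz continuity. The bound on $|\tilde u-u|$ is clear from the formula for $u''$.
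\end{proof}

The second lemma removes $\rho$ by an oscillation which is constant along the streamlines to leading order.

\begin{lem}\label{step2}
There is a pair $(u^+,\Phi^+)$ which satisfies \eqref{adm2} and \eqref{adm3} with $n+1$ in place of $n$, and such that
$$[u^+-u,\Phi^+-\Phi]_{\lambda_{n+1}}\le C\delta_n^{1/4},\qquad|u^+-u|\le C/\lambda_n.$$
\end{lem}

\begin{proof}
Let $\mu$ and $(\tilde u,\tilde\Phi)$ be given by Lemma~\ref{step1}, and let $\tilde\rho$, $\tilde\kappa$ be the corresponding errors. Put $\tau=4C_1\delta_n^{1/2}\le1$ and define $a>0$ by
$$1+\tfrac12a^2=(1+\tau)(1+\tilde\rho).$$
Thus $a=\sqrt{2\tau}\,\big(1+(1+\tau)\tilde\rho/\tau\big)^{1/2}$. Since $\|(1+\tau)\tilde\rho/\tau\|_\mu\le1/2$, we have $\|a\|_\mu\le C\delta_n^{1/4}$. Let $\Lambda=\lambda_{n+1}/20$, which exceeds $4\mu$ for large $n$, and set
$$u^+=\tilde u+\frac a\Lambda\sin\Lambda\tilde u,\qquad\Phi^+=(1+\tau)\tilde\Phi-\frac1{\Lambda^2}\Big(2a\cos\Lambda\tilde u+\frac{a^2}8\cos2\Lambda\tilde u\Big).$$
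Outside $Q_{R_{n+1}}$, these are functions of $x_1+x_2$, because $\tilde u$, $\tilde\Phi$ and $a$ are. Clearly $|u^+-u|\le C/\lambda_n$.

In the rest of the proof, $O(\cdot)$ refers to the norm $\|\cdot\|_{\lambda_{n+1}}$. As $\|\nabla\tilde u\|_\mu\le3$, Lemma~\ref{norms}(c) shows that the sines and cosines of $\Lambda\tilde u$ and $2\Lambda\tilde u$ are $O(1)$. By Lemma~\ref{norms}(b), $\nabla a=O(\delta_n^{1/4}\mu)$, $\nabla^2a=O(\delta_n^{1/4}\mu^2)$ and $\nabla^2\tilde u=O(\mu)$. With $\eta=\delta_n^{1/4}\mu/\Lambda$, it follows that
\begin{align*}
\nabla u^+&=(1+a\cos\Lambda\tilde u)\,\nabla\tilde u+O(\eta),\\
\nabla^2\Phi^+&=(1+\tau)\nabla^2\tilde\Phi+\big(2a\cos\Lambda\tilde u+\tfrac12a^2\cos2\Lambda\tilde u\big)\,\nabla\tilde u\otimes\nabla\tilde u+O(\eta).
\end{align*}
Together with Lemma~\ref{step1}, this proves the bound on $[u^+-u,\Phi^+-\Phi]_{\lambda_{n+1}}$. Furthermore,
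$$(1+a\cos\Lambda\tilde u)^2=1+\tfrac12a^2+2a\cos\Lambda\tilde u+\tfrac12a^2\cos2\Lambda\tilde u,$$
so \eqref{decomp} and the definition of $a$ give
$$\nabla^2\Phi^+-\nabla u^+\otimes\nabla u^+\equiv(1+\tau)\,\tilde\kappa\,\mathrm{diag}(1,0)+O(\eta).$$
Since $\lambda_{n+1}^{\alpha_*}\le\lambda_n$ for large $n$, we conclude that
$$\|\rho(u^+,\Phi^+)\|_{\lambda_{n+1}}+\|\kappa(u^+,\Phi^+)\|_{\lambda_{n+1}}\le C\big(\lambda_{n+1}^{-1}+\eta\big)\le C\,256^n\,\lambda_n\,\lambda_{n+1}^{-1-\alpha_*}.$$
By \eqref{room}, this is at most $(n+1)^{-8}\lambda_{n+2}^{-4\alpha_*}=\delta_{n+1}$ for large $n$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{th3}]
Let $\zeta$ be the cutoff of Lemma~\ref{norms}(e) with $R=d=1/2$. For a small absolute constant $c_0>0$ and all large $m$, the pair
$$u_m=u^0+c_0\delta_m\zeta,\qquad\Phi_m=\Phi^0$$
is $m$-admissible, with $[u_m-u^0,0]_{\lambda_m}\le\delta_m$. Applying Lemma~\ref{step2} repeatedly, we obtain $n$-admissible pairs $(u_n,\Phi_n)$ for all $n\ge m$. Indeed, \eqref{adm1} is preserved because the norms are nonincreasing in $\lambda$ and $\delta_m+C\sum_{n\ge m}\delta_n^{1/4}\le\eps_0/2$ for large $m$.

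By Lemma~\ref{norms}(f),
$$\|\nabla u_{n+1}-\nabla u_n\|_{C^{0,\alpha_*}}+\|\nabla^2\Phi_{n+1}-\nabla^2\Phi_n\|_{C^{0,\alpha_*}}\le C\lambda_{n+1}^{\alpha_*}\delta_n^{1/4}=Cn^{-2}.$$
Hence $u_n$ converges uniformly to a function $u$, and $\nabla u_n$ and $\nabla^2\Phi_n$ converge in $C^{0,\alpha_*}(\R^2)$. By \eqref{decomp} and \eqref{adm2}, the limit of $\nabla^2\Phi_n$ has the form $\nabla u\otimes\nabla u+p\,\mathrm{Id}$. Its cofactor matrix is divergence free. Therefore $v=\nabla^\perp u$ is a flow, and
$$\|v-(-1,1)\|_{C^{0,\alpha_*}(\R^2)}\le C/m.$$
By \eqref{adm3}, $u$ coincides outside $Q_2$ with a function of $x_1+x_2$.

If $v$ were a shear flow, it would thus be parallel to $(-1,1)$, and $u$ would be constant on the line $\{x_1+x_2=0\}$. But $|u-u_m|\le C\sum_{n\ge m}\lambda_n^{-1}\le C/\lambda_m$, so
$$u(0,0)-u(3,-3)\ge c_0\delta_m-C/\lambda_m.$$
This is positive for large $m$, since $\log(\delta_m\lambda_m)\sim(1-4\alpha_*b)\,b^m$ and $4\alpha_*b=1/b<1$. Hence $v$ is not a shear flow.

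It remains to apply a fixed similarity of the plane, which maps the direction $(-1,1)$ to $(1,0)$ and $Q_2$ into the prescribed disc, to multiply the velocity by a constant, and to take $m$ large enough in terms of $\eps$.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{CVY} R.~M. Chen, A.~F. Vasseur and C. Yu, Non-uniqueness for continuous solutions to 1D hyperbolic systems, arXiv:2407.02927.

\bibitem{CS} A. Choffrut and L. Sz\'ekelyhidi Jr., Weak solutions to the stationary incompressible Euler equations, \emph{SIAM J. Math. Anal.} 46 (2014), 4060--4074.

\bibitem{CET} P. Constantin, W. E and E.~S. Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation, \emph{Comm. Math. Phys.} 165 (1994), 207--209.

\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi Jr., Dissipative continuous Euler flows, \emph{Invent. Math.} 193 (2013), 377--407.

\bibitem{DR} F. De Regibus and D. Ruiz, Monotone heteroclinic solutions to semilinear PDEs in cylinders and applications, \emph{Calc. Var. Partial Differential Equations} 64 (2025).

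\bibitem{GR} V. Giri and R.-O. Radu, The Onsager conjecture in 2D: a Newton--Nash iteration, \emph{Invent. Math.} 238 (2024), 691--768.

\bibitem{G} M. Gubinelli, Controlling rough paths, \emph{J. Funct. Anal.} 216 (2004), 86--140.

\bibitem{GLXX} C. Gui, Q. Li, C. Xie and H. Xu, Pressure estimates and classifications for steady $H^1_{\rm loc}$-solutions to two-dimensional incompressible Euler equations, arXiv:2609.32647.

\bibitem{GWXY} C. Gui, X. Wang, H. Xu and W. Yang, A necessary and sufficient condition for steady Euler flows to be shear flows in an infinite strip, arXiv:2611.29514.

\bibitem{GXX} C. Gui, C. Xie and H. Xu, On a classification of steady solutions to two-dimensional Euler equations, \emph{Comm. Math. Phys.} (2026), arXiv:2405.15327.

\bibitem{HN1} F. Hamel and N. Nadirashvili, Shear flows of an ideal fluid and elliptic equations in unbounded domains, \emph{Comm. Pure Appl. Math.} 70 (2017), 590--608.

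\bibitem{HN2} F. Hamel and N. Nadirashvili, A Liouville theorem for the Euler equations in the plane, \emph{Arch. Ration. Mech. Anal.} 233 (2019), 599--642.

\bibitem{I} P. Isett, A proof of Onsager's conjecture, \emph{Ann. of Math.} 188 (2018), 871--963.

\bibitem{K} A. K\"all\'en, Isometric embedding of a smooth compact manifold with a metric of low regularity, \emph{Ark. Mat.} 16 (1978), 29--50.

\bibitem{N} J. Nash, $C^1$ isometric imbeddings, \emph{Ann. of Math.} 60 (1954), 383--396.

\bibitem{Ne} A.~I. Neishtadt, The separation of motions in systems with rapidly rotating phase, \emph{J. Appl. Math. Mech.} 48 (1984), 133--139.

\bibitem{T} R. Tione, Rigidity of shear flows of the Euler equations in the plane, arXiv:2603.03153.

\bibitem{Y} L.~C. Young, An inequality of the H\"older type, connected with Stieltjes integration, \emph{Acta Math.} 67 (1936), 251--282.

\end{thebibliography}

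\end{document}
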